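\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[hmargin=3.2cm,vmargin=3.2cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\C}{\mathbf C}
\newcommand{\M}{\mathcal M}
\newcommand{\MM}{\overline{\mathcal M}}
\newcommand{\E}{\mathcal E}
\newcommand{\X}{\mathcal X}
\newcommand{\V}{\mathbb V}
\newcommand{\sym}{\mathbb S}
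\newcommand{\n}{\mathfrak n}
\newcommand{\OK}{\mathcal O_K}
\title{Cusp form motives and products of Heegner cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The conjectures of Beilinson and Bloch predict that over a number field the exterior product of two homologically trivial cycles is torsion in the Chow group. We prove this for the Heegner cycles, traced down to $\Q$, that one imaginary quadratic field defines on two cusp form motives. The even weights and the levels $\Gamma_0(N_1)$, $\Gamma_0(N_2)$ are arbitrary. In particular the Heegner cycle of every newform has square zero modulo rational equivalence. The proof constructs a vector-valued paramodular form with coefficients in the Chow group. A nonzero product would make a component of this form a Yoshida lift, and there are no paramodular Yoshida lifts.
\end{abstract}

\maketitle

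\section{Introduction}

Mumford \cite{Mum} discovered that a complex surface with a holomorphic $2$-form has an enormous group of zero-cycles on which the degree and the Albanese map vanish. Beilinson \cite{Bei} and Bloch \cite{Blo} conjectured that this never happens over a number field: a cycle of any dimension with trivial class and trivial Abel--Jacobi invariant should be torsion. The simplest such cycles are the exterior products
\[ y\times y' \in \CH^\bullet(X\times X') \]
of two homologically trivial cycles. To prove that one of them vanishes one has to find a rational equivalence, and by Mumford's theorem it cannot come from a construction that works for general complex cycles.

Earlier results on such products mostly concern points on curves. Gazaki and Love \cite{GL} treat many pairs of elliptic curves by finding rational curves on Kummer surfaces. They also report an unpublished argument of Prasanna and Srinivas, which uses Heegner points for some particular pairs. Much less is known for cycles that are not algebraically equivalent to zero.

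Motives of cusp forms are a natural source of such cycles. They were constructed by Scholl \cite{Sch}. Consani and Faber \cite{CF} in level one, and Petersen \cite{Pet} in any level, found them as the alternating part of the moduli space $\MM_{1,k+1}(m)$ of pointed genus one curves with level structure. Write $M_k(N)$ for the motive of cusp forms of even weight $k+2$ for $\Gamma_0(N)$. An imaginary quadratic field $K$ and an ideal $\n$ with $\OK/\n\cong\Z/N\Z$ define a Heegner cycle $y_k(\n)$ on $M_k(N)$, which we take to be traced down to $\Q$. It is homologically trivial, and its height is given by central derivatives of $L$-functions \cite{GZ,SZh}. For $k>0$ Heegner cycles are the standard examples of nontorsion elements of Griffiths groups \cite{Schoen,Lil}.

In this paper we prove (Theorem \ref{main}) that
\[ y_k(\n)\times y_{k'}(\n')=0 \quad\text{in}\quad \CH^\bullet\bigl(M_k(N_1)\otimes M_{k'}(N_2)\bigr)_\Q \]
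for all even $k,k'\geq0$, all levels $N_1,N_2$, and every $K$ in which the primes dividing $N_1N_2$ split. It follows (Theorem \ref{newforms}) that any two Heegner cycles belonging to the same newform have product zero, even when they come from different fields. This is only a part of the conjecture for these motives. We say nothing about cycles that are not special, and for two different newforms together with two different fields we need a nonvanishing hypothesis on $L$-values.

The rational equivalences are not written down one at a time. We consider all pairs of isogenous CM points on $X_0(N_1)\times X_0(N_2)$ at once, and form a generating series of cycles in the fibers above them. This is a version with coefficients, in the manner of Funke and Millson \cite{FM}, of Kudla's series of special cycles. Following W.~Zhang \cite{WZh}, we study it through its Fourier--Jacobi expansion. The Fourier--Jacobi coefficients are controlled by the theorem of Gross, Kohnen and Zagier \cite{GKZ} and its recent extension to higher weight by Du \cite{Du}. Du's theorem concerns the groups $\Gamma_0(N)$. We use two different lattices of homomorphisms so that no other groups are needed, and this makes the series \emph{paramodular}. The same choice finishes the proof. The relevant Hecke eigenvalues of the series are those of a Yoshida lift, and by Arthur's multiplicity formula a holomorphic Yoshida lift is never paramodular \cite{Schm}. The idea of killing a cycle by showing that the representation it would generate cannot occur is used, with a local obstruction, by Qiu and Zhang \cite{QZ}.

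Section 2 recalls the motives and the cycles, and Section 3 contains the two facts we need about paramodular forms. In Section 4 we prove that the generating series is modular, and in Section 5 we compute the action of the Hecke operators on it. The vanishing theorems are deduced in Section 6.

\section{Background}

We work over $\C$ and take Chow groups with complex coefficients. Nothing is lost, since rational Chow groups inject under extension of the base field and of the coefficients. We write $e(z)=\exp(2\pi iz)$. A sum over a groupoid means the sum over isomorphism classes, weighted by $1/|\Aut|$.

\subsection{Cusp form motives}

Let $Y_0(N)$ be the stack of cyclic isogenies $\phi\colon E\to E_1$ of degree $N$, and let $\E^k_N\to Y_0(N)$ be the $k$th fibered power of the universal curve $E$. The group $\sym_{k+1}$ acts on $\E_N^k$ through $E^k=E^{k+1}/E$.

For $k>0$ choose a multiple $m\geq3$ of $N$. Let $M_k(N)$ be the summand of the motive of $\MM_{1,k+1}(m)$ that is alternating under $\sym_{k+1}$ and invariant under the subgroup of $\GL_2(\Z/m\Z)$ which is upper triangular modulo $N$. This is the motive of cusp forms of weight $k+2$ for $\Gamma_0(N)$ \cite[Section 5]{Pet}. We put $M_0(N)=h^1(X_0(N))$. The next proposition lets us ignore the boundary.

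\begin{prop}\label{open}
Let $k>0$ and let $X$ be a smooth Deligne--Mumford stack. Restriction to the common open part gives an isomorphism
\[ \CH^\bullet(M_k(N)\times X)\cong \CH^\bullet(\E^k_N\times X)[\sgn]. \]
\end{prop}

\begin{proof}
Put $n=k+1$. It suffices to work in level $m$. There $\M_{1,n}(m)$ is open both in $\MM_{1,n}(m)$ and in the $k$th fibered power of the universal curve. The alternating projector kills every class fixed by a transposition. By the localization sequence it is enough to show that the classes supported on either complement are spanned by such classes. For the fibered power this is clear, since the complement is a union of diagonals, each fixed pointwise by a transposition.

By \cite[Sections 4.2 and 4.3]{Pet}, the coarse space of a boundary divisor of $\MM_{1,n}(m)$ is the image of $\MM_{1,n-s+1}(m)\times\MM_{0,s+1}$ or of $\MM_{0,n+2}$ under a finite map compatible with the markings. The spaces $\MM_{0,\bullet}$ satisfy the K\"unneth formula for Chow groups, and their Chow groups are spanned by strata \cite{Keel}. In $\MM_{0,s+1}$ every stratum has a vertex carrying two of the $s$ markings. In $\MM_{0,n+2}$ a stratum with no vertex carrying two of the $n$ markings is a chain of trivalent vertices. It is therefore a point, whose class is fixed by $\sym_n$.
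\end{proof}

For $k=0$ the Manin--Drinfeld theorem identifies $\CH^\bullet(Y_0(N)\times X)$ with the quotient of $\CH^\bullet(X_0(N)\times X)$ by $[\infty]\times\CH^\bullet(X)$. So restriction to $Y_0(N)\times X$ is injective on $\CH^\bullet(M_0(N)\times X)$. Treating the two factors in turn, we may in all cases work on $\E^k_{N_1}\times\E^{k'}_{N_2}$.

\subsection{Cycles in the fibers}

By a theorem of O'Sullivan \cite{OS}, every algebraic homology class on a complex abelian variety has a distinguished lift to the Chow group. These lifts form a subring which contains the symmetric divisors and is stable under pullback and pushforward along homomorphisms. On a product of elliptic curves all Hodge classes are algebraic.

Regard $\Sym^kH_1(E)$ as the subspace $\Sym^kH_1(E)\otimes\Lambda^k\Z^k$ of $H_k(E^k)$. It is alternating under $\sym_{k+1}$. If $c\in\Sym^kH_1(E,\C)$ is a linear combination of Hodge classes, we write
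\[ [\phi;c]\in\CH^\bullet(\E_N^k)[\sgn] \]
for the pushforward of its distinguished lift from the fiber over $\phi\colon E\to E_1$. In the same way $[\phi,\phi';c]$ is defined on $\E^k_{N_1}\times\E^{k'}_{N_2}$ for $c\in\Sym^kH_1(E)\otimes\Sym^{k'}H_1(E')$.

The intersection form identifies a homomorphism $x\colon E\to E'$ with an element of $H_1(E)\otimes H_1(E')$, and an endomorphism $w$ of trace zero with an element of $\Sym^2H_1(E)$. When $x$ and $w$ are regarded as tensors, their products and powers are taken in the commutative algebra $\Sym H_1(E)\otimes\Sym H_1(E')$. Let $\dagger$ denote the dual isogeny. For isogenies $\psi$ out of $E$ and $\psi'$ out of $E'$ we have
\begin{equation}\label{push}
(\psi\otimes\psi')_*x=\psi'\circ x\circ\psi^\dagger,\qquad \psi_*w=\psi\circ w\circ\psi^\dagger .
\end{equation}
For $x_1,x_2\colon E\to E'$ we put
\[ (x_1,x_2)=x_2^\dagger x_1+x_1^\dagger x_2\in\Z,\qquad w(x_1,x_2)=x_2^\dagger x_1-x_1^\dagger x_2\in\End(E). \]

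For a prime $p\nmid N$ the Hecke correspondence $T_p$ takes $[\phi;c]$ to $\sum_\psi[\psi(\phi);\psi_*c]$. Here $\psi$ runs over the $p+1$ isogenies of degree $p$ out of $E$, and $\psi(\phi)$ is the transported level structure. The Fricke correspondence $W$ takes $[\phi;c]$ to $[\phi^\dagger;\phi_*c]$. It commutes with $T_p$, and $W^2=N^k$ on these classes.

\subsection{Heegner cycles}

Let $a\geq0$, and let $D<0$ and $r$ be integers with $D\equiv r^2\pmod{4N}$. The \emph{Heegner cycle} of type $(D,r)$ is
\[ h_{N,a}(D,r)=\sum_{(\phi,w)}[\phi;w^a]\in\CH^{a+1}(\E_N^{2a}). \]
The sum is over $\phi\in Y_0(N)(\C)$ and $w\in\End(E)$ such that $w\circ w=D$ and $(r-w)/2$ is an endomorphism killing $\ker\phi$. Writing $(r-w)/2=y^\dagger\phi$, we may equally sum over the homomorphisms $y\colon E\to E_1$ with $(y,\phi)=r$ and $\deg y=(r^2-D)/4N$. Then $w=w(y,\phi)$.

\begin{thm}[Gross--Kohnen--Zagier, Borcherds, Du]\label{du}
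For all $N\geq1$ and $a\geq0$ the series
\[ \sum_{4Nn>r^2}h_{N,a}(r^2-4Nn,r)\,e(n\tau+r\zeta) \]
lies in $J^{\rm cusp}_{a+2,N}\otimes\CH^{a+1}(\E_N^{2a})$, where $J^{\rm cusp}_{a+2,N}$ is the space of Jacobi cusp forms of weight $a+2$ and index $N$.
\end{thm}

For $a=0$ this is \cite{GKZ}, in the form given by \cite{Bor} and \cite{McG}; there is no constant term because the Hodge class is torsion on $Y_0(N)$. For $a>0$ it is the untwisted case of \cite[Theorem 1.2]{Du}, restricted to the open Kuga--Sato variety and rewritten by the theta decomposition \cite[\S5]{EZ}. Du scales each CM class to self-intersection $\pm1$ and then multiplies by $(|D|/4N)^{a/2}$. This differs from our $w^a$ by a factor depending only on $N$ and $a$.

\begin{prop}\label{classical}
Each $h_{N,a}(D,r)$ is a finite sum of simultaneous eigenvectors for the $T_p$ with $p\nmid2N$. Their eigenvalues are those of eigenforms in $S_{2a+2}(\Gamma_0(N))$.
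\end{prop}

\begin{proof}
By \eqref{push}, $T_p$ takes pairs of type $(D,r)$ to pairs of type $(p^2D,pr)$. A pair $(\phi,w)$ of the latter type occurs once for each sublattice $\Lambda\subset H_1(E,\Z_p)$ of index $p$ with $w\in\Sym^2\Lambda$. The number of these is $1$ if $p\nmid w$, it is $1+(\frac Dp)$ if $p$ divides $w$ exactly once, and it is $p+1$ if $p^2\mid w$. Hence
\[ T_p\,h(D,r)=h(p^2D,pr)+\Bigl(\frac Dp\Bigr)p^a\,h(D,r)+p^{2a+1}h(D/p^2,r/p), \]
where $r/p$ is computed modulo $2N$ and the last term is zero unless $p^2\mid D$. This is the formula for the Hecke operator on $J^{\rm cusp}_{a+2,N}$ \cite[Theorem 4.5]{EZ}. That space has a basis of eigenforms, whose eigenvalues occur in $S_{2a+2}(\Gamma_0(N))$ \cite{SZ}. Now expand the series of Theorem \ref{du} in this basis.
\end{proof}

\section{Paramodular forms}

Let $j\geq0$ be even, and let $\C[u]_j$ be the space of forms of degree $j$ in the column vector $u=(u_1,u_2)$. A cusp form of weight $(j,\kappa)$ for the paramodular group $K(N)\subset\Sp_4(\Q)$ is a $\C[u]_j$-valued holomorphic function with
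\[ F(\gamma Z)(u)=\det(CZ+D)^\kappa\,F(Z)\bigl((CZ+D)^tu\bigr),\qquad \gamma=\begin{pmatrix}*&*\\C&D\end{pmatrix}\in K(N), \]
and with an expansion
\[ F\begin{pmatrix}\tau&\zeta\\ \zeta&\sigma\end{pmatrix}=\sum_T a(T)\,e(n\tau+r\zeta+Nm\sigma)=\sum_{m\geq1}F_m(\tau,\zeta;u)\,e(Nm\sigma). \]
Here $T=(n,r,Nm)$ runs over the positive definite forms $nu_1^2+ru_1u_2+Nmu_2^2$ with $n,r,m\in\Z$. We set $a(T)=0$ for all other $T$. These cusp forms make up a finite-dimensional space $S_{j,\kappa}(K(N))$.

Each $F_m$ is a Jacobi form of weight $(j,\kappa)$ and index $M=Nm$. This means two things. First, $a(T\circ g)(u)=a(T)(gu)$ for $g=\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$. Second, for $\gamma=\left(\begin{smallmatrix}*&*\\c&d\end{smallmatrix}\right)\in\SL_2(\Z)$ and $J=c\tau+d$,
\begin{equation}\label{jacobi}
F_m\bigl(\gamma\tau,\zeta/J;u_1,u_2\bigr)=J^\kappa\,e\bigl(Mc\zeta^2/J\bigr)\,F_m(\tau,\zeta;Ju_1,c\zeta u_1+u_2).
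\end{equation}
The Fricke involution of $K(N)$ is $Z\mapsto AZA^t$, where $A=N^{-1/2}\left(\begin{smallmatrix}0&N\\1&0\end{smallmatrix}\right)$. Note that $(n,r,Nm)\circ A=(m,r,Nn)$.

\begin{prop}\label{formal}
Let $F=\sum_{m\geq1}F_m\,e(Nm\sigma)$ be a formal series with coefficients $a(T)\in\C[u]_j$ as above. Suppose that each $F_m$ converges to a Jacobi form of weight $(j,\kappa)$ and index $Nm$. Suppose also that $a(T\circ A)(u)=\pm a(T)(Au)$, with a sign independent of $T$. Then $F\in S_{j,\kappa}(K(N))$.
\end{prop}

\begin{proof}
For $j=0$ this is the theorem of Aoki, Ibukiyama and Poor \cite{AIP}; for earlier results of this kind see \cite{BR}. We reduce to that case. Let $\Gamma$ be generated by $K(N)$ and the Fricke involution. Let $\langle\ ,\ \rangle$ be the nondegenerate $\SL_2$-invariant pairing on $\C[u]_j$. If $G$ is a cusp form of weight $(j,\lambda)$ for $\Gamma$, then $\langle F,G\rangle$ satisfies the hypotheses with weight $(0,\kappa+\lambda+j)$. So it converges.

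Suppose that an element of $\Gamma$ other than $\pm1$ fixes a divisor pointwise. Let $\alpha,\beta$ be the eigenvalues of $CZ+D$ at a point of the divisor. Exactly two of $\alpha^2,\alpha\beta,\beta^2$ equal $1$, so $\{\alpha,\beta\}=\{1,-1\}$. Thus outside a set of codimension two, the stabilizer of $Z$ in $\Gamma/\pm1$ is trivial or is generated by an involution with $\det(CZ+D)=-1$. For large $\lambda$ the values at $Z$ of the forms $G$ fill the invariants of the stabilizer. Using both parities of $\lambda$, we find $G_0,\dots,G_j$ whose values at $Z$ form a basis of $\C[u]_j$.

Let $\delta=\det(G_0,\dots,G_j)$. By Cramer's rule $\delta F$ is the expansion of a holomorphic modular form $H$. The meromorphic form $H/\delta$ does not depend on the choice of the $G_i$. So it is holomorphic outside codimension two, and hence everywhere. Its expansion is $F$, because the scalar formal series form an integral domain.
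\end{proof}

For $p\nmid N$ the Hecke operator $T(p)$ replaces $a(T)(u)$ by
\begin{equation}\label{Tp}
a(pT)(u)+p^{\kappa-2}\sum_g a(pT\circ g^{-1})(gu)+p^{j+2\kappa-3}a(T/p)(u).
\end{equation}
Here $g$ runs over $p+1$ integral matrices of determinant $p$ with upper right entry divisible by $N$, one for each lattice $g^{-1}\Z^2$ containing $\Z^2$ with index $p$. The $T(p)$ are simultaneously diagonalizable on $S_{j,\kappa}(K(N))$.

\begin{prop}\label{noyoshida}
Let $\kappa\geq2$. Let $f$ and $f'$ be elliptic cuspidal eigenforms with trivial character, of weights $j+2\kappa-2$ and $j+2$ and of any levels. No nonzero $F\in S_{j,\kappa}(K(N))$ satisfies
\[ T(p)F=\bigl(a_p(f)+p^{\kappa-2}a_p(f')\bigr)F\quad\text{for almost all }p. \]
\end{prop}

\begin{proof}
This is essentially due to Schmidt \cite{Schm}; we only have to allow for knowing $T(p)$ alone. Suppose $F$ exists. Let $\pi$ be an irreducible constituent of the cuspidal representation of $\mathrm{PGSp}_4$ that it generates. Let $t_p(\,\cdot\,)$ denote the trace of the unitarily normalized Satake parameter. Then
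\[ t_p(\pi)=t_p(f)+t_p(f') \]
for almost all $p$, and this is bounded by Deligne's theorem. By Arthur's classification \cite{Art}, \cite[\S1]{Schm}, the parameter of $\pi$ is of one of three kinds.

It may be nontrivial on Arthur's $\SL_2$. Then it is $\chi[4]$, $\chi_1[2]\boxplus\chi_2[2]$, $\mu\boxplus\chi[2]$ or $\mu[2]$, where the characters have order at most two and $\mu$ is cuspidal on $\GL_2$. In each case $t_p(\pi)$ is unbounded. In the third case this follows from $|t_p(\mu)|\leq2p^{1/4}$, and in the fourth from the divergence of $\sum|t_p(\mu)|^2/p$.

It may be a cuspidal representation $\Pi$ of $\GL_4$. Then $L(\Pi\times f,s)$ is holomorphic and nonzero at $s=1$. The higher prime powers in its logarithm converge there, by the bounds of \cite{LRS}. So $\sum t_p(\pi)t_p(f)p^{-s}$ stays bounded as $s\to1^+$. But $\sum(t_p(f)+t_p(f'))t_p(f)p^{-s}$ tends to infinity.

Finally it may be of Yoshida type $\mu_1\boxplus\mu_2$. At a finite place the only member of the local packet with a paramodular vector is the generic one \cite[Theorem 1.1]{Schm}. Arthur's multiplicity formula requires an even number of nongeneric components, so $\pi_\infty$ is generic too. This is impossible since $F$ is holomorphic; compare \cite[\S2]{Schm}.
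\end{proof}

\section{The generating series}

Fix levels $N_1,N_2$ and even integers $k\geq k'\geq0$. Put
\[ N=N_1N_2,\qquad b=(k-k')/2,\qquad j=k',\qquad \kappa=b+2. \]

\begin{defn}
Let $T=(n,r,Nm)$ be positive definite. Let $\X(T)$ be the groupoid of tuples $(\phi,\phi',x_1,x_2)$, where $\phi\colon E\to E_1$ is a point of $Y_0(N_1)$, $\phi'\colon E'\to E_1'$ is a point of $Y_0(N_2)$, and
\[ x_1\in\Hom(E,E'),\qquad x_2\in\phi'^\dagger\circ\Hom(E_1,E_1')\circ\phi \]
are such that $x(u)=u_1x_1+u_2x_2$ has degree $T(u)$ for all $u\in\Z^2$. Define
\[ c(x;u)=x(u)^{k'}\,w(x_1,x_2)^b\in\Sym^kH_1(E)\otimes\Sym^{k'}H_1(E') \]
and
\[ z(T)(u)=\sum_{\X(T)}[\phi,\phi';c(x;u)]\ \in\ \CH^\bullet(\E^k_{N_1}\times\E^{k'}_{N_2})\otimes\C[u]_j. \]
Let $\Phi=\sum_{m\geq1}\Phi_m\,e(Nm\sigma)$ be the formal series with coefficients $z(T)$.
\end{defn}

The sum is finite, because $x_2^\dagger x_1$ is an endomorphism of $E$ of discriminant $r^2-4Nmn<0$. For an invertible matrix $g$ we have
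\begin{equation}\label{covariant}
c(x\circ g;u)=\det(g)^b\,c(x;gu).
\end{equation}

\subsection{The Fourier--Jacobi coefficients}

\begin{prop}\label{fj}
Each $\Phi_m$ is a Jacobi form of weight $(j,\kappa)$ and index $Nm$, with coefficients in a finite-dimensional subspace of the Chow group.
\end{prop}

\begin{proof}
The first condition on a Jacobi form follows from \eqref{covariant}, on replacing $x_1$ by $x_1+x_2$. We prove convergence and \eqref{jacobi} in three steps.

\emph{Step 1: reduction to a modular curve.} Consider the stack of triples $(\phi,\phi',x_2)$ with $x_2$ as in the definition and of degree $Nm$. On each of its finitely many components $\mathcal Y$ we have $x_2=\ell x_0$, with $x_0$ cyclic of degree $N_0=Nm/\ell^2$. The map $\mathcal Y\to Y_0(N_0)$ given by $x_0$ is finite \'etale, and $\mathcal Y\to Y_0(N_1)\times Y_0(N_2)$ is finite. The contribution of $\mathcal Y$ to $\Phi_m$ is $\ell^b\Psi(\tau,\ell\zeta;u_1,\ell u_2)$, where
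\[ \Psi(\tau,\zeta;u)=\sum\bigl[\phi,\phi';(u_1y+u_2x_0)^{k'}w(y,x_0)^b\bigr]\,e\bigl(\deg(y)\tau+(y,x_0)\zeta\bigr). \]
This sum is over the points of $\mathcal Y$ together with a homomorphism $y\colon E\to E'$ not proportional to $x_0$. It suffices to prove \eqref{jacobi} for $\Psi$, with index $N_0$. No condition relates $y$ to $\phi$ or $\phi'$, so the index set is pulled back from $Y_0(N_0)$. This is the reason for our choice of lattices.

Let $U=H_1(E,\C)$ and $U'=H_1(E',\C)$. Put $\V=\Sym^kU\otimes\Sym^{k'}U'$, and let $V=\Hom(U,U')$ with the quadratic form $Q=\deg$. The stabilizer $G$ of $x_0$ in $\SL(U)\times\SL(U')$ is isomorphic to $\SL_2$. The triple $(U,U',x_0)$ is the same at all points of $\mathcal Y$, up to an isomorphism which is unique modulo $G$. So $G$-equivariant constructions make sense on all of $\mathcal Y$.

Let $\rho\colon\Sym^{2a}U\to\V$ be linear and $G$-equivariant. By the first fundamental theorem for $\SL_2$, it is induced by a polynomial in the invariant classes of degree two on $E^{2a}\times E^k\times E'^{k'}$. These are spanned by classes of symmetric divisors which are defined over $\mathcal Y$. So $\rho$ comes from a relative correspondence over $\mathcal Y$, which preserves distinguished lifts on every fiber. Take the series of Theorem \ref{du} for $N_0$, pull it back to $\mathcal Y$, apply this correspondence and push forward. We find that
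\begin{equation}\label{basic}
\sum\bigl[\phi,\phi';\rho\bigl(w(y,x_0)^a\bigr)\bigr]\,e\bigl(Q(y)\tau+(y,x_0)\zeta\bigr)
\end{equation}
is a Jacobi cusp form of weight $a+2$ and index $N_0$.

\emph{Step 2: general polynomials.} Let $\Delta$ be the Laplacian of the bilinear form $(\ ,\ )$ on $V$. Put $v=\im\tau$ and $\alpha=\im\zeta/v$. For a $G$-equivariant polynomial map $P\colon V\to\V$, homogeneous of degree $d$, define
\[ \Theta_P=\sum\bigl[\phi,\phi';(e^{-\Delta/8\pi v}P)(y+\alpha x_0)\bigr]\,e\bigl(Q(y)\tau+(y,x_0)\zeta\bigr). \]
The tensors here are combinations of Hodge classes, since they are fixed by the stabilizer of $y$ in $G$, which is the Hodge group. We claim that $\Theta_P$ transforms under $\SL_2(\Z)$ like a scalar Jacobi form of weight $d+2$ and index $N_0$.

Write $y=tx_0+y^\perp$. The map $y\mapsto w(y,x_0)$ identifies $x_0^\perp$ with $\Sym^2U$. The harmonic polynomials of degree $a$ on $x_0^\perp$ form the irreducible representation $\Sym^{2a}U$, and are the coordinates of $w(y,x_0)^a$. So we may assume that
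\[ P(y)=t^i\,Q(y^\perp)^l\,\rho\bigl(w(y,x_0)^a\bigr),\qquad d=i+2l+a. \]
For $i=l=0$ the series $\Theta_P$ is \eqref{basic}. Let $\sum_\mu h_\mu(\tau)\vartheta_\mu(\tau,\zeta)$ be its theta decomposition, where $\mu$ runs modulo $2N_0$. The factor $h_\mu$ collects the dependence on $y^\perp$, and $\vartheta_\mu$ the dependence on $t$.

The operator $R_\lambda=2i\,\partial_\tau+\lambda/v$ raises the weight of a modular form from $\lambda$ to $\lambda+2$. For a homogeneous polynomial $P'$ of degree $d'$ on $x_0^\perp$ one has
\[ R_{d'+3/2}\Bigl((e^{-\Delta/8\pi v}P')\,e(Q\tau)\Bigr)=-4\pi\,\bigl(e^{-\Delta/8\pi v}(QP')\bigr)\,e(Q\tau). \]
This follows from Euler's identity and the relation $e^{s\Delta}y_\nu e^{-s\Delta}=y_\nu+2s\,\partial_\nu$ in orthonormal coordinates. Applying these operators $l$ times to the vector $(h_\mu)$ proves the claim for $i=0$.

The operator $\partial_\zeta+4\pi iN_0\alpha$ raises the weight of a Jacobi form of index $N_0$ by one. Since $\Delta$ acts on functions of $t$ as $\partial_t^2/2N_0$, the same relation gives
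\[ (\partial_\zeta+4\pi iN_0\alpha)\,\Theta_P=4\pi iN_0\,\Theta_{tP}. \]
This proves the claim in general. It also shows that $\Theta_P$ converges and has coefficients in a finite-dimensional space.

\emph{Step 3: our polynomial.} Take $P(y)=y^{k'}w(y,x_0)^b$, which has degree $j+\kappa-2$. View its values as polynomial functions of $(h,h')\in U\times U'$. Up to a constant,
\[ P(y)(h,h')=\langle yh,h'\rangle^{k'}\langle yh,x_0h\rangle^b. \]
For fixed $h$ this depends only on $yh$. The two coordinates of $yh$ span a totally isotropic plane in the dual of $V$. Hence $P$ is harmonic. So are the polynomials $P_i$, of degree $j+\kappa-2-i$, defined by $P(y+\varepsilon x_0)=\sum_i\varepsilon^iP_i(y)$. Therefore
\[ \Psi(\tau,\zeta;1,\alpha+\varepsilon)=\sum_i\varepsilon^i\,\Theta_{P_i}(\tau,\zeta). \]
Let $\alpha'$ be the value of $\alpha$ at $(\gamma\tau,\zeta/J)$. One checks that $\alpha'+c\zeta=J\alpha$. By Step 2,
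\[ \Psi(\gamma\tau,\zeta/J;1,\alpha'+\varepsilon)=J^{j+\kappa}e(N_0c\zeta^2/J)\,\Psi(\tau,\zeta;1,\alpha+\varepsilon/J). \]
As $\Psi$ is homogeneous of degree $j$ in $u$, this is \eqref{jacobi} for $u=(1,\alpha'+\varepsilon)$. Since $\varepsilon$ is arbitrary, the proof is complete.
\end{proof}

\subsection{The involution}

Let $\iota=N_1^{-k/2}N_2^{-k'/2}\,W\otimes W$. It is an involution of the span of the classes $[\phi,\phi';c]$.

\begin{prop}\label{fricke}
We have $\iota\,z(T)(u)=(-1)^b\,z(T\circ A)(Au)$.
\end{prop}

\begin{proof}
Given an object of $\X(T)$, write $x_2=\phi'^\dagger\tilde x_1\phi$ and put $\tilde x_2=\phi'x_1\phi^\dagger$. Then
\[ (\phi,\phi',x_1,x_2)\longmapsto(\phi^\dagger,\phi'^\dagger,\tilde x_1,\tilde x_2) \]
is an equivalence $\X(T)\to\X(T\circ A)$. By \eqref{push}, the map $(\phi\otimes\phi')_*$ takes $x_1$ to $\tilde x_2$ and $x_2$ to $N\tilde x_1$, and it takes $w(x_1,x_2)$ to $-N_1w(\tilde x_1,\tilde x_2)$. So it takes $c(x;u)$ to
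\[ (-N_1)^b\,c(\tilde x;Nu_2,u_1)=(-1)^bN_1^{k/2}N_2^{k'/2}\,c(\tilde x;Au).\qedhere \]
\end{proof}

\begin{thm}\label{modular}
For every linear functional $\lambda$ on $\CH^\bullet(\E^k_{N_1}\times\E^{k'}_{N_2})$, the series $\lambda(\Phi)$ lies in $S_{j,\kappa}(K(N))$.
\end{thm}

\begin{proof}
By Propositions \ref{fj} and \ref{fricke}, both series $\lambda(\Phi\pm\iota\Phi)$ satisfy the hypotheses of Proposition \ref{formal}.
\end{proof}

\section{Hecke operators}

For $p\nmid2N$ consider the correspondence
\[ H_p=T_p\otimes1+p^b\,(1\otimes T_p) \]
on $\E^k_{N_1}\times\E^{k'}_{N_2}$. The next identity is a version for cycles of Eichler's commutation relation, as used by Yoshida \cite{Yos} for theta series.

\begin{prop}\label{eichler}
We have $H_p\Phi=T(p)\Phi$, where $H_p$ acts on the cycles and $T(p)$ acts by \eqref{Tp}.
\end{prop}

\begin{proof}
Let $\psi$ and $\psi'$ be isogenies of degree $p$ out of $E$ and $E'$. By \eqref{push},
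\[ (\psi\otimes1)_*c(x;u)=c(x\psi^\dagger;u),\qquad p^b(1\otimes\psi')_*c(x;u)=c(\psi'x;u). \]
The condition on $x_2$ only involves primes dividing $N$. It follows that
\[ H_p\,z(T)(u)=\sum_{\X(pT)}\nu(x)\,[\phi,\phi';c(x;u)]. \]
Here $\nu(x)$ is the number of subgroups of order $p$ in $E$ killed by $x_1$ and $x_2$, plus the number of those in $E'$ killed by $x_1^\dagger$ and $x_2^\dagger$.

Modulo $p$, the maps $x_1,x_2$ span a space of $2\times2$ matrices on which the determinant vanishes. If this space has dimension two, its members have a common kernel or a common image but not both, so $\nu=1$. If it has dimension one then $\nu=2$, and if it is zero then $\nu=2(p+1)$. In all three cases
\[ \nu(x)=1+\#\{\text{lines in }\mathbf F_p^2\text{ on which }x\equiv0\}+p\cdot\mathbf 1_{x\equiv0}. \]

The first term contributes $z(pT)(u)$. The lines correspond to the matrices $g$ in \eqref{Tp}. The map $x$ vanishes on the line belonging to $g$ exactly when $x=x'\circ g$ with $x'\in\X(pT\circ g^{-1})$. By \eqref{covariant} the second term therefore contributes $p^b\sum_gz(pT\circ g^{-1})(gu)$, and the third contributes $p^{1+2b+k'}z(T/p)(u)$. Since $b=\kappa-2$ and $1+2b+k'=j+2\kappa-3$, this is \eqref{Tp}.
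\end{proof}

\begin{thm}\label{kill}
There is a polynomial $R$ in finitely many variables $X_p$, $p\nmid2N$, such that
\begin{enumerate}
\item the correspondence $R(H_p)$ kills $z(T)$ for every $T$;
\item $R\bigl(a_p(f)+p^ba_p(f')\bigr)=1$ for all eigenforms $f\in S_{k+2}(\Gamma_0(N_1))$ and $f'\in S_{k'+2}(\Gamma_0(N_2))$.
\end{enumerate}
\end{thm}

\begin{proof}
The systems of eigenvalues of the $T(p)$ on $S_{j,\kappa}(K(N))$ form a finite set. So do the systems appearing in (2). As $k+2=j+2\kappa-2$ and $k'+2=j+2$, Proposition \ref{noyoshida} says that these two sets are disjoint. Choose $R$ equal to $0$ on the first and $1$ on the second. For every functional $\lambda$, Proposition \ref{eichler} and Theorem \ref{modular} give $\lambda(R(H_p)\Phi)=R(T(p))\lambda(\Phi)=0$.
\end{proof}

\section{Products of Heegner cycles}

Let $K\subset\C$ be an imaginary quadratic field of discriminant $D$. For a curve $E$ with complex multiplication by $\OK$ we identify $\End(E)$ with $\OK$ by the action on the tangent space. Let $k=2a$. Let $\n$ be a product of split primes with $\OK/\n\cong\Z/N_1\Z$. Put
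\[ P_k(\n)=\sum_E\bigl[E\to E/E[\n];(\sqrt D)^a\bigr],\qquad y_k(\n)=P_k(\n)+(-1)^aP_k(\bar\n), \]
where the sum is over the curves with $\End(E)=\OK$ and $\sqrt D$ is regarded as an element of $\Sym^2H_1(E)$. The cycle $y_k(\n)$ is the trace of $P_k(\n)$ from $K$ to $\Q$. If $r^2\equiv D\pmod{4N_1}$ and $\n=(N_1,(r-\sqrt D)/2)$, then
\begin{equation}\label{yh}
y_k(\n)=h_{N_1,a}(D,r).
\end{equation}
By Section 2.1 we may regard $y_k(\n)$ as a cycle on $M_k(N_1)$. For $k=0$ this means that we subtract a multiple of a cusp to obtain degree zero.

\begin{thm}\label{main}
Let $k,k'\geq0$ be even and let $N_1,N_2\geq1$. Let $K$ be an imaginary quadratic field in which all primes dividing $N_1N_2$ split. Let $\n,\n'$ be ideals with $\OK/\n\cong\Z/N_1\Z$ and $\OK/\n'\cong\Z/N_2\Z$. Then
\[ y_k(\n)\times y_{k'}(\n')=0\quad\text{in}\quad\CH^\bullet\bigl(M_k(N_1)\otimes M_{k'}(N_2)\bigr)_\Q. \]
\end{thm}

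\begin{proof}
We may assume $k\geq k'$. Write $k=2a$ and $k'=2a'$, so that $b=a-a'$. Choose $r$ with $r^2\equiv D\pmod{4N}$. Up to nonzero scalars the Atkin--Lehner correspondences permute the cycles $y_k(\n)$ transitively, and likewise on the second factor. So we may take
\[ \n=\bigl(N_1,(r-\sqrt D)/2\bigr),\qquad \n'=\bigl(N_2,(r+\sqrt D)/2\bigr). \]
Every $\SL_2(\Z)$-class of positive forms of discriminant $D$ contains a form $(n,r_1,Nm)$ with $r_1\equiv r\pmod{2N}$ \cite[Section I.1]{GKZ}. Choose one such $T$ in each class. We first express the product through the $z(T)$.

Let $(\phi,\phi',x_1,x_2)$ be an object of $\X(T)$. Since $D$ is fundamental, both $E$ and $E'$ have endomorphism ring $\OK$, and $x_1,x_2$ is a basis of $\Hom(E,E')$. Put
\[ w=x_2^\dagger x_1-x_1^\dagger x_2,\qquad w'=x_1x_2^\dagger-x_2x_1^\dagger . \]
Then $w'\circ x_2=x_2\circ w$, so $w=\eta\sqrt D$ and $w'=\eta\sqrt D$ with the same sign $\eta$. The isogeny $x_2$ is cyclic, because it is part of a basis. So $\ker\phi$ and $\ker\phi'$ are necessarily the subgroups of order $N_1$ and $N_2$ of $\ker x_2$ and $\ker x_2^\dagger$. Conversely, since $N$ divides $\deg x_2$, every basis with degree form $T$ gives an object of $\X(T)$ in this way. From $x_1^\dagger x_2=(r_1-w)/2$ and $x_1x_2^\dagger=(r_1+w')/2$ we see that the two kernels are $E[\n]$ and $E'[\n']$ if $\eta=1$. If $\eta=-1$ they are $E[\bar\n]$ and $E'[\bar\n']$.

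Next we claim that
\begin{equation}\label{quadric}
Nm\,x_1^2-r_1\,x_1x_2+n\,x_2^2=\gamma_T\,ww'\quad\text{in }\Sym^2H_1(E)\otimes\Sym^2H_1(E'),
\end{equation}
where $\gamma_T\neq0$ depends only on $T$. Let $\epsilon,\bar\epsilon$ and $\epsilon',\bar\epsilon'$ be eigenbases for $\OK$ in the two homology groups. Then $\Hom(E,E')\otimes\C$ is spanned by $\xi=\epsilon\bar\epsilon'$ and $\bar\xi$. Scale them so that $\alpha\xi+\bar\alpha\bar\xi$ has degree $|\alpha|^2$. On expanding, the left side of \eqref{quadric} becomes $-D\,\xi\bar\xi$. The tensor $ww'$ is also a nonzero multiple of $\epsilon\bar\epsilon\epsilon'\bar\epsilon'$. The ratio is invariant under $\SL_2(\C)\times\SL_2(\C)$, which by Witt's theorem acts transitively on the pairs with degree form $T$. This proves the claim.

Raise \eqref{quadric} to the power $a'$ and multiply by $w^b$. We see that there is a linear functional $L_T$ on $\C[u]_j$, depending only on $T$, which takes $c(x;u)$ to $w^aw'^{a'}$.

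Now fix $E$, $E'$ and $\eta$. The bases of $\Hom(E,E')$ with sign $\eta$ form one $\SL_2(\Z)$-orbit. Exactly $|\OK^\times|$ of them have one of our chosen forms as degree form. Hence
\[ \sum_TL_T\bigl(z(T)\bigr)=|\OK^\times|\Bigl(P_k(\n)\times P_{k'}(\n')+(-1)^{a+a'}P_k(\bar\n)\times P_{k'}(\bar\n')\Bigr). \]
The operator $N_1^{-a}W$ interchanges $P_k(\n)$ and $P_k(\bar\n)$. Applying $1+(-N_1)^{-a}W\otimes1$ to the right side therefore gives $|\OK^\times|\,y_k(\n)\times y_{k'}(\n')$.

Let $R$ be as in Theorem \ref{kill}. Since $W\otimes1$ commutes with the $H_p$, part (1) of that theorem shows that $R(H_p)$ kills $y_k(\n)\times y_{k'}(\n')$. On the other hand, \eqref{yh} and Proposition \ref{classical} show that this product is a sum of eigenvectors for the $H_p$ with eigenvalues $a_p(f)+p^ba_p(f')$. By part (2), $R(H_p)$ fixes it. So it is zero.
\end{proof}

Let $f$ be a newform of weight $2a+2$ for $\Gamma_0(N_1)$ with root number $-1$. By \cite{SZ} there is a Jacobi form $\varphi_f\in J^{\rm cusp}_{a+2,N_1}$ with the eigenvalues of $f$, unique up to a scalar. Let $c_f(D,r)$ be its Fourier coefficients. By Theorem \ref{du} and the proof of Proposition \ref{classical}, there is a single cycle $y_f$ such that the $f$-component of $h_{N_1,a}(D,r)$ is $c_f(D,r)\,y_f$ for \emph{all} $D$ and $r$. We call $y_f$ the Heegner cycle of $f$. It has nonzero height when $L'(f,a+1)\neq0$ \cite{GKZ,SZh,Du}.

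\begin{thm}\label{newforms}
Let $f$ and $f'$ be newforms of even weight, with trivial character and root number $-1$.
\begin{enumerate}
\item We have $y_f\times y_f=0$.
\item We have $y_f\times y_{f'}=0$ if there is an imaginary quadratic field, split at all primes dividing the two levels, such that the twists of both $f$ and $f'$ by its character have nonzero central value.
\end{enumerate}
\end{thm}

\begin{proof}
Let $D$ be a negative fundamental discriminant, prime to the level and congruent to $r^2$ modulo four times the level. Then $|c_f(D,r)|^2$ is a nonzero multiple of the central value of the twist of $f$ by $D$ \cite[Section II.4]{GKZ}. So (2) follows by projecting the relation of Theorem \ref{main} to its $(f,f')$-component. When $f=f'$, a field as in (2) exists by Waldspurger's nonvanishing theorem; see \cite{BFH}.
\end{proof}

\begin{rem}
The cycles $z(T)$ include much more than we have used. Their span involves nonmaximal orders and nontrivial class group characters. It also involves the Hodge classes on $E^k\times E'^{k'}$ that are not products, which are related to the generalized Heegner cycles of \cite{BDP}. Theorem \ref{kill} shows that all of them are killed by one correspondence, which acts as the identity on the cohomology of $M_k(N_1)\otimes M_{k'}(N_2)$. To conclude that they all vanish one needs the analogue of Proposition \ref{classical} for these more general cycles. When $k=k'=0$ this holds, since the Hecke algebra then acts through endomorphisms of Jacobians. We have not proved it in higher weight.
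\end{rem}

\begin{thebibliography}{99}
\small

\bibitem{AIP} H.~Aoki, T.~Ibukiyama and C.~Poor, \emph{Formal series of Jacobi forms}, preprint, 2024.

\bibitem{Art} J.~Arthur, \emph{The endoscopic classification of representations: orthogonal and symplectic groups}, AMS Colloquium Publications 61, 2013.

\bibitem{Bei} A.~Beilinson, \emph{Height pairing between algebraic cycles}, in: $K$-theory, arithmetic and geometry, Lecture Notes in Math. 1289, Springer, 1987.

\bibitem{BDP} M.~Bertolini, H.~Darmon and K.~Prasanna, \emph{Generalized Heegner cycles and $p$-adic Rankin $L$-series}, Duke Math. J. 162 (2013).

\bibitem{Blo} S.~Bloch, \emph{Algebraic cycles and values of $L$-functions}, J. Reine Angew. Math. 350 (1984).

\bibitem{Bor} R.~Borcherds, \emph{The Gross--Kohnen--Zagier theorem in higher dimensions}, Duke Math. J. 97 (1999).

\bibitem{BR} J.~H. Bruinier and M.~Westerholt-Raum, \emph{Kudla's modularity conjecture and formal Fourier--Jacobi series}, Forum Math. Pi 3 (2015).

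\bibitem{BFH} D.~Bump, S.~Friedberg and J.~Hoffstein, \emph{Nonvanishing theorems for $L$-functions of modular forms and their derivatives}, Invent. Math. 102 (1990).

\bibitem{CF} C.~Consani and C.~Faber, \emph{On the cusp form motives in genus 1 and level 1}, in: Moduli spaces and arithmetic geometry, Adv. Stud. Pure Math. 45, 2006.

\bibitem{Du} T.~Du, \emph{Modularity of Heegner cycles and arithmetic inner products on Kuga--Sato varieties}, arXiv:2611.31153.

\bibitem{EZ} M.~Eichler and D.~Zagier, \emph{The theory of Jacobi forms}, Progress in Math. 55, Birkh\"auser, 1985.

\bibitem{FM} J.~Funke and J.~Millson, \emph{Cycles with local coefficients for orthogonal groups and vector-valued Siegel modular forms}, Amer. J. Math. 128 (2006).

\bibitem{GL} E.~Gazaki and J.~Love, \emph{Torsion phenomena for zero-cycles on a product of curves over a number field}, Res. Number Theory 10 (2024).

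\bibitem{GKZ} B.~Gross, W.~Kohnen and D.~Zagier, \emph{Heegner points and derivatives of $L$-series II}, Math. Ann. 278 (1987).

\bibitem{GZ} B.~Gross and D.~Zagier, \emph{Heegner points and derivatives of $L$-series}, Invent. Math. 84 (1986).

\bibitem{Keel} S.~Keel, \emph{Intersection theory of moduli space of stable $n$-pointed curves of genus zero}, Trans. Amer. Math. Soc. 330 (1992).

\bibitem{Lil} D.~Lilienfeldt, \emph{Heegner cycles in Griffiths groups of Kuga--Sato varieties}, arXiv:2107.06731.

\bibitem{LRS} W.~Luo, Z.~Rudnick and P.~Sarnak, \emph{On the generalized Ramanujan conjecture for $\GL(n)$}, Proc. Sympos. Pure Math. 66, Part 2, 1999.

\bibitem{McG} W.~McGraw, \emph{The rationality of vector valued modular forms associated with the Weil representation}, Math. Ann. 326 (2003).

\bibitem{Mum} D.~Mumford, \emph{Rational equivalence of $0$-cycles on surfaces}, J. Math. Kyoto Univ. 9 (1969).

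\bibitem{OS} P.~O'Sullivan, \emph{Algebraic cycles on an abelian variety}, J. Reine Angew. Math. 654 (2011).

\bibitem{Pet} D.~Petersen, \emph{Cusp form motives and admissible $G$-covers}, Algebra Number Theory 6 (2012).

\bibitem{QZ} C.~Qiu and W.~Zhang, \emph{Vanishing results in Chow groups for the modified diagonal cycles}, Tunis. J. Math. 6 (2024).

\bibitem{Schm} R.~Schmidt, \emph{Packet structure and paramodular forms}, Trans. Amer. Math. Soc. 370 (2018).

\bibitem{Schoen} C.~Schoen, \emph{Complex multiplication cycles on elliptic modular threefolds}, Duke Math. J. 53 (1986).

\bibitem{Sch} A.~J. Scholl, \emph{Motives for modular forms}, Invent. Math. 100 (1990).

\bibitem{SZ} N.-P. Skoruppa and D.~Zagier, \emph{Jacobi forms and a certain space of modular forms}, Invent. Math. 94 (1988).

\bibitem{Yos} H.~Yoshida, \emph{Siegel's modular forms and the arithmetic of quadratic forms}, Invent. Math. 60 (1980).

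\bibitem{SZh} S.~Zhang, \emph{Heights of Heegner cycles and derivatives of $L$-series}, Invent. Math. 130 (1997).

\bibitem{WZh} W.~Zhang, \emph{Modularity of generating functions of special cycles on Shimura varieties}, thesis, Columbia University, 2009.

\end{thebibliography}

\end{document}
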